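\documentclass[a4paper,12pt]{article}

\usepackage[leqno]{amsmath}
\usepackage{amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{exa}[lemma]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cl}{\operatorname{cl}}

\title{Spherical codes with fixed inner products\\ come from set systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper, we show that every spherical code in $\R^n$ whose inner
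products lie in a fixed finite set contains a subcode, of proportion
bounded below independently of $n$, which is isometric to a weighted
set system on at most $2n$ points. It follows that the maximum size of
such a code has the same order of magnitude as the maximum size of a
uniform set system with prescribed intersection sizes. If there are
$k\geq2$ inner products and none is negative, then the code becomes an
ordinary set system on $n$ points after the deletion of $O(n^{k-1})$
vectors. The proofs extend the fat vertices of Hoffman graphs to
arbitrary codes. As an application, if a graph has smallest eigenvalue
at least $-m$, where $m\geq2$ is an integer, and the rank $n$ of $A+mI$
is large, then it has at most $n(n-1)/(m(m-1))$ vertices, with equality
exactly for the block graphs of Steiner systems.
\end{abstract}

\section{Introduction}

P.~J.~Cameron, J.~M.~Goethals, J.~J.~Seidel, and E.~E.~Shult
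\cite{CGSS} represented a graph with smallest eigenvalue at least $-2$
by vectors of norm $2$ with inner products $0$ and $1$. The
classification of root systems then shows that, with finitely many
connected exceptions, these vectors are combinatorial objects: in a
suitable basis, each of them has two non-zero coordinates.

Below $-2$, root systems no longer suffice. A.~J.~Hoffman \cite{Hof}
worked with large cliques instead, and R.~Woo and A.~Neumaier \cite{WN}
turned these cliques into the fat vertices of Hoffman graphs. They
described the fat Hoffman graphs with smallest eigenvalue at least
$-1-\sqrt2$. A.~Munemasa, Y.~Sano, and T.~Taniguchi \cite{MST} reached
$-1-\tau$, where $\tau$ is the golden ratio, and the bound $-3$ was
treated in \cite{JKMT,KYY3}. For an arbitrary bound, H.~K.~Kim,
J.~H.~Koolen, and J.~Y.~Yang \cite{KKY} proved a structure theorem in
terms of large near-cliques. See also \cite{KYY}, and \cite{CKLY} for
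signed graphs.

Behind these results lies a general question. For a set
$L\subseteq[-1,1)$, an $L$-code is a set of unit vectors with mutual
inner products in $L$. Graphs with smallest eigenvalue at least
$-\lambda$ correspond to $L=\{0,1/\lambda\}$. Signed graphs, systems of
lines with prescribed angles, and vectors of a given norm in integral
lattices correspond to other finite sets $L$. The question is whether
the conclusion of \cite{CGSS} persists for every $L$, that is, whether
$L$-codes of large dimension always come from set systems.

Much is known about the maximum size $N_L(n)$ of an $L$-code in $\R^n$.
P.~Delsarte, J.~M.~Goethals, and J.~J.~Seidel \cite{DGS} proved
$N_L(n)=O(n^{|L|})$. I.~Balla, F.~Dr\"axler, P.~Keevash, and B.~Sudakov
\cite{BDKS} confirmed a conjecture of B.~Bukh \cite{Bukh} by showing
that $N_L(n)=O(n^k)$ if $L$ has $k$ non-negative elements and its
negative elements are bounded away from $0$. They also showed that this
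order is attained for some $L$. For $k=1$ the growth is linear, and the
leading constant was studied in \cite{JTYZZ,JTYZZ2,LSZ}. Integrality
conditions for very large codes were found in \cite{LRS,Noz}. To our
knowledge, for $k\geq2$ there has been no general description of the
codes, and the order of $N_L(n)$ was known only for special sets $L$.

In this paper, we answer the question for all sets $L$ as in
\cite{BDKS}, and in particular for all finite $L$. We show that a fixed
positive proportion of every $L$-code in $\R^n$ is a weighted set system
on at most $2n$ points (Theorem~\ref{thm:main}). For example, among any
vectors of norm $m$ in an integral lattice, a proportion depending only
on $m$ is isometric to a set of $(0,1)$-vectors. Let $M(n,r,S)$ be the
maximum number of $r$-subsets of an $n$-set with all intersection sizes
in $S$. This function has been studied extensively since the work of
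M.~Deza, P.~Erd\H{o}s, and P.~Frankl \cite{DEF}. We prove that for every
$L$ there are $r$ and $S$ such that
\[
N_L(n)=\Theta\bigl(M(n,r,S)\bigr).
\]
If the non-negative elements of $L$ are rational, then $r$ is a common
denominator and $S$ is the set of numerators
(Theorem~\ref{thm:order}). Thus the geometric problem and the
combinatorial problem are equivalent up to constant factors. In
particular, every rational number $\rho\geq1$ is the growth exponent of
$N_L(n)$ for some finite $L$, and the bound of \cite{BDKS} drops to
$O(n^{k-1})$ unless a chain of divisibility conditions holds
(Corollaries~\ref{cor:rational} and~\ref{cor:div}).

If $k\geq2$ and $L$ has no negative element, then more is true: all but
$O(n^{k-1})$ vectors of an $L$-code form an ordinary set system on $n$
points (Theorem~\ref{thm:top}). This yields the asymptotic size of
two-distance sets with fixed non-negative inner products in the
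quadratic case. For graphs we obtain an exact extremal theorem, valid
for every integral bound on the smallest eigenvalue
(Theorem~\ref{thm:graph}).

The new step is to attach to a code fat vertices of several levels, and
to show that on a large subcode every inner product is the norm of the
highest common fat neighbor. With a single non-trivial level, these are
the fat vertices of \cite{Hof,WN,KKY}, and for graphs
Theorem~\ref{thm:main} is close to the result of \cite{KKY}. Large
equiangular subsets are also the main tool of \cite{Bukh,BDKS}, and
their weak limits are used in the model-theoretic study of Hilbert
spaces by A.~Chevalier and E.~Hrushovski \cite{CH}. For finite $L$,
Proposition~\ref{prop:label} is related to the problem of decomposing
matrices of bounded factorization norm into blocky matrices \cite{HHH};
we use no result on that problem. The second ingredient is the
sunflower method of Z.~F\"uredi \cite{Fur}. Our constants come from
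Ramsey's theorem and are very far from optimal. We do not determine
$M(n,r,S)$ itself in any new case.

\section{Preliminaries}

\subsection{Spherical codes and set systems}

The \emph{norm} of a vector $x$ is $\ip xx=\|x\|^2$. Two sets of vectors
are \emph{isometric} if there is a bijection between them which
preserves inner products. We write $\overline P$ for the mean of a
finite non-empty set $P$ of vectors, $\one_A$ for the incidence vector
of a set $A$, and $[t]$ for $\{1,\dots,t\}$.

\begin{defi}
Let $L\subseteq[-1,1)$. An \emph{$L$-code} is a finite set of unit
vectors in which any two distinct vectors have inner product in $L$. We
denote by $N_L(n)$ the maximum size of an $L$-code in $\R^n$. The set
$L$ is \emph{admissible} if there are $0<\beta\leq1$ and
$0\leq\alpha_1<\dots<\alpha_k<1$, with $k\geq1$, such that
\[
\{\alpha_1,\dots,\alpha_k\}\subseteq L\subseteq
[-1,-\beta]\cup\{\alpha_1,\dots,\alpha_k\}.
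\]
\end{defi}

Every finite set $L$ with a non-negative element is admissible. The
remaining finite sets are of no interest here, since
$N_L(n)\leq1+1/\beta$ if $L\subseteq[-1,-\beta]$.

Throughout the paper, $L$ is a fixed admissible set. We put
$\alpha_0:=-\beta$ and $\alpha_{k+1}:=1$, and we fix a positive number
$\gamma$ smaller than each of
$\beta,\alpha_2-\alpha_1,\dots,\alpha_{k+1}-\alpha_k$. Implied constants
may depend on $L$, but not on $n$ or on the code.

\begin{defi}
Let $S\subseteq\{0,\dots,r-1\}$. An \emph{$(n,r,S)$-system} is a family
of $r$-subsets of an $n$-set in which any two distinct members $A,A'$
satisfy $|A\cap A'|\in S$. We denote its maximum size by $M(n,r,S)$.
\end{defi}

Restricting a system to a random subset of the points shows that
$M(n,r,S)/\binom nr$ is non-increasing for $n\geq r$. Hence multiplying
$n$ by a constant changes $M(n,r,S)$ by at most a constant factor.

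\begin{exa}\label{ex:system}
Let $\alpha\geq0$ and $\delta>0$ satisfy $\alpha+r\delta=1$, and choose
$\theta\geq0$ with $2r\theta\sqrt\delta+n\theta^2=\alpha$. For
$r$-subsets $A$ of $[n]$, the vectors
$x_A:=\sqrt\delta\,\one_A+\theta\one_{[n]}$ satisfy
$\ip{x_A}{x_{A'}}=\alpha+\delta|A\cap A'|$. Thus an $(n,r,S)$-system
gives an $(\alpha+\delta S)$-code in $\R^n$ of the same size.
\end{exa}

We shall use the following known results.

\begin{theorem}\label{thm:known}
\begin{itemize}
\item[{\rm(i)}] {\rm(\cite{RW})} $M(n,r,S)\leq n^{|S|}$.
\item[{\rm(ii)}] {\rm(\cite{DEF})} Let $S=\{l_1<\dots<l_k\}$ and
$l_{k+1}:=r$. If $n$ is large, then
$M(n,r,S)\leq\prod_{i=1}^k(n-l_i)/(r-l_i)$. Moreover,
$M(n,r,S)=O(n^{k-1})$ unless $l_{i+1}-l_i$ divides $l_{i+2}-l_{i+1}$ for
all $1\leq i<k$.
\item[{\rm(iii)}] {\rm(\cite{Rodl,Wil})}
$M(n,r,\{0,\dots,k-1\})=(1+o(1))\binom nk/\binom rk$, and
$M(n,r,\{0,1\})=n^2/(r(r-1))+O(n)$.
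\item[{\rm(iv)}] {\rm(\cite{Fra})} For every rational number
$\rho\geq1$, there are $r$ and $S$ with $M(n,r,S)=\Theta(n^\rho)$.
\end{itemize}
\end{theorem}

\subsection{Hoffman graphs}

\begin{defi}[\cite{WN}]
A \emph{Hoffman graph} is a graph whose vertices are divided into
\emph{slim} and \emph{fat} ones, so that no two fat vertices are
adjacent and each fat vertex has a slim neighbor. Let
$\mathfrak K_{1,m}$ be the Hoffman graph with one slim vertex and $m$
fat vertices. A Hoffman graph is a \emph{sum of copies of}
$\mathfrak K_{1,m}$ if each slim vertex has exactly $m$ fat neighbors,
and two distinct slim vertices have one common fat neighbor if they are
adjacent and none otherwise. The graph induced on its slim vertices is
then called a \emph{$\{\mathfrak K_{1,m}\}$-line graph}.
\end{defi}

Thus the $\{\mathfrak K_{1,m}\}$-line graphs with at most $n$ fat
vertices are the intersection graphs of $(n,m,\{0,1\})$-systems. If
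every pair of points lies in a member, then the system is a
\emph{Steiner system} $S(2,m,n)$, and the graph is its \emph{block
graph}.

\begin{exa}\label{ex:graph}
Let $G$ be a graph with adjacency matrix $A$ and smallest eigenvalue at
least $-\lambda$, where $\lambda>1$. Then $I+A/\lambda$ is the Gram
matrix of a $\{0,1/\lambda\}$-code in $\R^n$, where $n$ is the rank of
$A+\lambda I$.
\end{exa}

\subsection{Sunflowers}

\begin{lemma}\label{lm:mean}
Let $h$ be a positive integer, $\epsilon\geq0$, $\alpha\in[0,1]$, and
$\eta:=2\sqrt{\epsilon+1/h}$. Let $P$ be a finite set of vectors of norm
at most $1$, any two of which have inner product within $\epsilon$ of
$\alpha$. Let $Q\subseteq P$ with $|Q|\geq h$. Then the following hold:
\begin{itemize}
\item[{\rm(i)}] $\|\overline Q\|^2$ is within $\eta^2/4$ of $\alpha$.
\item[{\rm(ii)}] For every vector $w$ of norm at most $1$, fewer than
$2h$ vectors $p\in P$ satisfy $|\ip{p-\overline Q}{w}|>\eta$.
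\end{itemize}
\end{lemma}

\begin{proof}
Let $Q'\subseteq P$ with $|Q'|\geq h$. The pairs $(p,p)$ form a
proportion at most $1/h$ of $Q\times Q'$, so
$\ip{\overline Q}{\overline{Q'}}$ is within $\epsilon+1/h=\eta^2/4$ of
$\alpha$. This gives (i), and also
$\|\overline Q-\overline{Q'}\|\leq\eta$. If (ii) failed, then $h$ of the
exceptional vectors would give inner products of the same sign. They
would form a set $Q'$ with $|\ip{\overline{Q'}-\overline Q}{w}|>\eta$, a
contradiction.
\end{proof}

\begin{remark}\label{rem:two}
Suppose that $P$ and $P'$ both satisfy the hypothesis of
Lemma~\ref{lm:mean}, possibly with different values of $\alpha$, and
have at least $2h$ elements. Applying (ii) twice, we find $p\in P$ and
$p'\in P'$ such that $\ip{\overline P}{\overline{P'}}$ is within $2\eta$
of $\ip p{p'}$.
\end{remark}

\begin{defi}
Let $V_1,\dots,V_t$ be pairwise disjoint finite sets, and let
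$\F\subseteq V_1\times\dots\times V_t$ be non-empty. For $x,y\in\F$, put
$I(x,y):=\{i\in[t]\mid x_i=y_i\}$. For $I\subsetneq[t]$, a
\emph{sunflower with kernel} $I$ is a subset of $\F$ in which any two
distinct members $y,z$ satisfy $I(y,z)=I$. Let $s\geq2$, and let $\J$ be
a set of proper subsets of $[t]$. We say that $\F$ is
\emph{$s$-homogeneous with structure} $\J$ if the following hold:
\begin{itemize}
\item[(H1)] $I(x,y)\in\J$ for all distinct $x,y\in\F$;
\item[(H2)] for all $x\in\F$ and $I\in\J$, there is a sunflower $P(x,I)$
of size $s$ with kernel $I$ whose members agree with $x$ on $I$.
\end{itemize}
We choose $P(x,I)$ so that it depends only on $I$ and the restriction
$x|_I$. We also put $\J^*:=\J\cup\{[t]\}$ and $P(x,[t]):=\{x\}$.
\end{defi}

The next lemma is due to F\"uredi. We include a proof, since we need to
keep the given sets $V_i$.

\begin{lemma}[\cite{Fur}]\label{lm:furedi}
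Every non-empty $\F\subseteq V_1\times\dots\times V_t$ contains an
$s$-homogeneous family of size at least
$\frac12(2^{t+1}st)^{-2^t}|\F|$.
\end{lemma}

\begin{proof}
Suppose that $\J$ satisfies (H1); at first we take all proper subsets of
$[t]$. As long as (H2) fails in the current family for some $x$ and
$I\in\J$, delete the class of all current members which agree with $x$
on $I$. If at least half of $\F$ is left, then we are done.

Otherwise, for some $I\in\J$, the classes deleted on account of $I$
contain at least $2^{-t-1}|\F|$ members in total. In each of these
classes, take a maximal sunflower with kernel $I$. It has fewer than $s$
members, and every member of the class agrees with one of them in some
position outside $I$. Hence a proportion at least $1/(st)$ of the class
has a common entry in some position outside $I$. Keep only these
members. Two kept members of the same class agree on more than $I$, and
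members of different classes do not agree on $I$. So we obtain a family
of size at least $(2^{t+1}st)^{-1}|\F|$ which satisfies (H1) with
$\J\setminus\{I\}$. This can happen at most $2^t$ times.
\end{proof}

\begin{lemma}\label{lm:generic}
Let $\F$ be $s$-homogeneous with structure $\J$. Let $x\in\F$ and
$I,J\in\J^*$. Then $I(y,z)=I\cap J$ for all but a proportion at most
$t/s$ of the pairs $(y,z)\in P(x,I)\times P(x,J)$. In particular, if
$s>t$, then $\J^*$ is closed under intersection.
\end{lemma}

\begin{proof}
All these pairs agree on $I\cap J$. If $i\notin I$, then the entries
$y_i$ with $y\in P(x,I)$ are distinct, so $y_i=z_i$ for a proportion at
most $1/s$ of the pairs. The same holds if $i\notin J$.
\end{proof}

\section{Main Results}

\subsection{The fat vertices of a spherical code}

Let $\Lambda:=[-1,-\beta]\cup\{\alpha_1,\dots,\alpha_{k+1}\}$. The
connected components of $\Lambda$ are more than $\gamma$ apart. If
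$\ip uv$ is within $\gamma/4$ of $\Lambda$, then we define the
\emph{rounded inner product} $[u,v]$ to be $\alpha_j$ if $\ip uv$ is
within $\gamma/4$ of $\alpha_j$ with $j\geq1$, and to be $\alpha_0$
otherwise. Two such inner products which differ by at most $\gamma/4$
are rounded to the same value.

\begin{lemma}\label{lm:fat}
There is an integer $b$, depending only on $k$ and $\gamma$, with the
following property. For every $L$-code $X$, there are pairwise disjoint
finite sets of vectors $Y_1,\dots,Y_k$ and $Y_{k+1}=X$ such that all
inner products in their union $Y$ are within $\gamma/4$ of $\Lambda$,
and the following hold:
\begin{itemize}
\item[{\rm(i)}] If $v\in Y_j$, then $[v,v]=\alpha_j$, and
$[u,v]<\alpha_j$ for all $u\in Y_1\cup\dots\cup Y_j$ other than $v$.
\item[{\rm(ii)}] Suppose that $P\subseteq Y_j$, $|P|\geq b$, and
$[p,p']$ takes the same value for all distinct $p,p'\in P$. Then there
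is $u\in Y_1\cup\dots\cup Y_{j-1}$ such that, for each $w\in Y$, fewer
than $b$ vectors $p\in P$ satisfy $[p,w]\neq[u,w]$.
\end{itemize}
\end{lemma}

\begin{proof}
For a positive integer $h$, put $\epsilon_{k+1}:=0$ and
\[
\eta_i:=2\sqrt{\epsilon_{i+1}+1/h},\qquad
\epsilon_i:=\epsilon_{i+1}+2\eta_i\qquad(i=k,\dots,1).
\]
These numbers tend to $0$ as $h\to\infty$. Choose $h$ so that
$\epsilon:=\epsilon_1\leq\gamma^2/400$, and put $b:=2h$. Note that $1/h$
and all $\eta_i$, $\epsilon_i$ are at most $\epsilon$.

We construct $Y_k,\dots,Y_1$ in this order, inside the convex hull of
$X$, so that all inner products in $Y_i\cup\dots\cup Y_{k+1}$ are within
$\epsilon_i$ of $\Lambda$, and all norms in $Y_i$ are within
$\epsilon_i$ of $\alpha_i$. This holds for $i=k+1$. Suppose that
$Y_{i+1},\dots,Y_{k+1}$ have been constructed. Let $Z_i$ be the set of
means $\overline Q$, where $Q$ runs over the $b$-subsets of the sets
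$Y_j$ $(j>i)$ such that $[p,p']=\alpha_i$ for all distinct $p,p'\in Q$.
We apply Lemma~\ref{lm:mean} with error $\epsilon_{i+1}$. By part (i) of
that lemma, all norms in $Z_i$ are within $\epsilon_i$ of $\alpha_i$. By
part (ii) and Remark~\ref{rem:two}, all inner products in
$Z_i\cup Y_{i+1}\cup\dots\cup Y_{k+1}$ are within $\epsilon_i$ of
$\Lambda$. Let $Y_i$ be a maximal subset of $Z_i$ in which
$[u,v]\neq\alpha_i$ for all distinct $u,v$.

We show (i). Clearly $[v,v]=\alpha_j$ for $v\in Y_j$, so the sets $Y_j$
are disjoint. If $u\in Y_i$ and $v\in Y_j$, then
\[
\ip uv\leq\tfrac12(\|u\|^2+\|v\|^2)\leq
\tfrac12(\alpha_i+\alpha_j)+\epsilon .
\]
For $i<j$ this gives $[u,v]<\alpha_j$. For $i=j$ it gives
$[u,v]\leq\alpha_j$, and equality for $u\neq v$ is excluded by the
choice of $Y_j$.

We show (ii). If the common value were $\alpha_0$, then we would have
$\|\overline P\|^2\leq1/b-(\beta-\epsilon)/2<0$. So by (i) it is
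$\alpha_i$ for some $1\leq i<j$. Let $Q$ be a $b$-subset of $P$. Then
$\overline Q\in Z_i$, and by maximality there is $u\in Y_i$ with
$[\overline Q,u]=\alpha_i$. Thus $\|\overline Q-u\|^2\leq4\epsilon$. Let
$w\in Y$. By Lemma~\ref{lm:mean} (ii), with fewer than $b$ exceptions,
every $p\in P$ satisfies
\[
|\ip{p-u}{w}|\leq\eta_i+2\sqrt\epsilon\leq\gamma/4,
\]
and hence $[p,w]=[u,w]$.
\end{proof}

For the rest of this subsection, we fix $X$ and $Y$ as in
Lemma~\ref{lm:fat}. The elements of $Y_j$ are said to have \emph{level}
$j$. We regard those of level at most $k$ as the fat vertices of $X$.

\begin{exa}
For the code of Example~\ref{ex:graph}, the elements of $Y_2$ are means
of large cliques, and two cliques give the same fat vertex if their
means are close. The set $Y_1$ contains at most one vector, which is
close to zero.
\end{exa}

\begin{defi}
We define $D(y)\subseteq Y$ by induction on the level of $y\in Y$. It
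consists of $y$ and all vectors $u$ of smaller level such that
\[
[v,y]=[v,v]\qquad\text{for all }v\in D(u).
\]
Let $E(y)$ be the set of all $p\in Y$ for which there is no
$u\in D(p)\setminus\{p\}$ such that $[u,w]=[p,w]$ for all $w\in D(y)$.
\end{defi}

The set $D(y)$ consists of $y$ and its fat neighbors. The set $E(y)$
consists of the vectors which $D(y)$ can distinguish from all their fat
neighbors. Observe that
\begin{equation}\label{eq:D}
u\in D(y)\quad\Longrightarrow\quad
[u,y]=[u,u]\ \text{ and }\ D(u)\subseteq D(y).
\end{equation}
Indeed, the first assertion holds since $u\in D(u)$. For the second, we
use induction on the level of $y$ and may assume $u\neq y$. If
$v\in D(u)$, then $D(v)\subseteq D(u)$ by induction. So every
$v'\in D(v)$ satisfies $[v',y]=[v',v']$, and $v\in D(y)$.

\begin{lemma}\label{lm:bounded}
There is an integer $d$, depending only on $k$ and $\gamma$, such that
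$|D(y)|\leq d$ and $|E(y)|\leq d$ for all $y\in Y$.
\end{lemma}

\begin{proof}
Let $P$ and $u$ be as in Lemma~\ref{lm:fat} (ii), and let
$W\subseteq Y$. We claim that if $|P|>b(|D(u)|+|W|)$, then
\begin{equation}\label{eq:pick}
\text{some $p\in P$ satisfies $u\in D(p)\setminus\{p\}$ and
$[p,w]=[u,w]$ for all $w\in W$.}
\end{equation}
Indeed, some $p\in P$ satisfies $[p,w]=[u,w]$ for all
$w\in W\cup D(u)$. For $v\in D(u)$ we then have $[v,p]=[v,u]=[v,v]$ by
(\ref{eq:D}), and the level of $u$ is smaller than that of $p$.

Let $R(a)$ be the Ramsey number for $k+2$ colors and a monochromatic
clique of size $a$. We color the pairs in $Y$ by their rounded inner
products. Put $d_0:=0$ and $d_j:=d_{j-1}+R(b(d_{j-1}+1)+1)$. We show by
induction on $j$ that every set $D(y)$ has at most $d_j$ elements of
level at most $j$. Otherwise $D(y)\cap Y_j$ contains a monochromatic set
$P$ of size $b(d_{j-1}+1)+1$. The vector $u$ given by Lemma~\ref{lm:fat}
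(ii) has level less than $j$, so $|D(u)|\leq d_{j-1}$. Apply
(\ref{eq:pick}) with $W=\{y\}$. Then $u\in D(p)\subseteq D(y)$, and
(\ref{eq:D}) gives
\[
\alpha_j=[p,p]=[p,y]=[u,y]=[u,u]<\alpha_j,
\]
a contradiction. Thus $|D(y)|\leq d_{k+1}$ for all $y$.

If $|E(y)\cap Y_j|\geq R(2bd_{k+1}+1)$, then this set contains a
monochromatic set $P$ of size $2bd_{k+1}+1$. Now (\ref{eq:pick}) with
$W=D(y)$ gives $p\in P$ with $p\notin E(y)$, a contradiction. Hence we
may take $d:=(k+1)R(2bd_{k+1}+1)$.
\end{proof}

\begin{prop}\label{prop:label}
There is $c_0>0$, depending only on $k$ and $\gamma$, such that every
non-empty $L$-code $X$ has a subset $X'$ with $|X'|\geq c_0|X|$ and the
following property. There are $t\leq d$, an injection
$x\mapsto(x_1,\dots,x_t)$ of $X'$ into a product
$V_1\times\dots\times V_t$, and a function $F$ from the subsets of $[t]$
to $\{\alpha_1,\dots,\alpha_{k+1}\}$, such that
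\[
\ip xy=F(I(x,y))\qquad\text{for all }x,y\in X'.
\]
\end{prop}

\begin{proof}
For each $x\in X$, list the elements of $D(x)$ as $x_1,x_2,\dots$.
Choose a map $\pi:Y\to\{0,1,\dots,d\}$ uniformly at random. We say that
$x$ \emph{survives} if $\pi(x_i)=i$ for all $i$, and $\pi$ vanishes on
$E(x)\setminus D(x)$. By Lemma~\ref{lm:bounded}, this has probability at
least $(d+1)^{-2d}$. Fix $\pi$ so that at least this proportion of $X$
survives. There are at most $(k+2)^d$ possibilities for the sequence of
levels of $x_1,x_2,\dots$. Let $X'$ be the set of surviving vectors with
the most frequent sequence $(j_1,\dots,j_t)$, and put
$V_i:=\pi^{-1}(i)$. The map $x\mapsto(x_1,\dots,x_t)$ is injective,
since $x$ is the only element of level $k+1$ in $D(x)$. For $x,y\in X'$
we have $D(x)\cap D(y)=\{x_i\mid i\in I(x,y)\}$.

Let $x,y\in X'$, and start with $z=x$. As long as $z\notin E(y)$,
replace $z$ by an element of $D(z)\setminus\{z\}$ having the same
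rounded inner products with all of $D(y)$. The level decreases at each
step, so we arrive at $z\in D(x)\cap E(y)$ with
\[
[z,w]=[x,w]\qquad\text{for all }w\in D(y).
\]
Since $x$ survives, $\pi(z)\neq0$. Since $y$ survives, it follows that
$z\in D(y)$. Taking $w=y$, we obtain $[x,y]=[z,y]=[z,z]$. In particular,
$\ip xy$ is non-negative and equal to $[z,z]$.

If $z'\in D(x)\cap D(y)$, then $[z,z']=[x,z']=[z',z']$. By
Lemma~\ref{lm:fat} (i), the level of $z'$ cannot exceed that of $z$.
Therefore
\[
\ip xy=\max\{[z',z']\mid z'\in D(x)\cap D(y)\}.
\]
So we may take $F(I):=\max_{i\in I}\alpha_{j_i}$, and
$F(\emptyset):=\alpha_1$.
\end{proof}

\subsection{The structure and the size of spherical codes}

\begin{defi}\label{df:homcode}
An \emph{$s$-homogeneous code} is a set $X$ of unit vectors, together
with a bijection $x\mapsto(x_1,\dots,x_t)$ onto an $s$-homogeneous
family in $V_1\times\dots\times V_t$, and positive \emph{weights}
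$w_1,\dots,w_t$, such that
\[
\ip xy=\sum_{i\in I(x,y)}w_i\qquad\text{for all }x,y\in X.
\]
We call $t$ the \emph{width} of $X$, and the elements of
$V_1\cup\dots\cup V_t$ its \emph{points}.
\end{defi}

Such a code is a weighted set system. It is isometric to the set of
vectors $\sum_i\sqrt{w_i}\,e_{x_i}$, where the $e_p$ are orthonormal
vectors indexed by the points.

\begin{theorem}\label{thm:main}
There are positive integers $t_0$ and $\kappa$, depending only on $k$
and $\gamma$, and for every $s\geq2$ there is $c=c(L,s)>0$, such that
the following holds. Every non-empty $L$-code $X$ in $\R^n$ contains an
$s$-homogeneous code of size at least $c|X|$, with width at most $t_0$
and at most $2n$ points. Each of its weights has the form
$\sum_{j=1}^{k+1}a_j\alpha_j$, where $a_j\in\Z$ and
$\sum_j|a_j|\leq\kappa$.
\end{theorem}

\begin{proof}
We may assume that $s$ is large in terms of $L$. By
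Proposition~\ref{prop:label} and Lemma~\ref{lm:furedi}, there is
$X'\subseteq X$ with $|X'|\geq c|X|$, which we identify with an
$s$-homogeneous family with $t\leq d$ positions and structure $\J$, such
that $\ip xy=F(I(x,y))$ on $X'$.

Let $\mu$ be the M\"obius function of $\J^*$, ordered by inclusion. In
this proof, all sums over sets are over members of $\J^*$. Put
\[
w(J):=\sum_{I\subseteq J}\mu(I,J)F(I),\qquad\text{so that}\qquad
F(I)=\sum_{J\subseteq I}w(J).
\]
Since $|\J^*|\leq2^d$, there is $\kappa$, depending only on $d$, with
$\sum_I|\mu(I,J)|\leq\kappa$. So $w(J)$ has the form stated in the
theorem. There are finitely many numbers of this form. Let $\omega$ be
the least absolute value of a non-zero one.

We first show that $w(J)\geq0$. Fix $x\in X'$, and put
\[
v:=\sum_{I\subseteq J}\mu(I,J)\overline{P(x,I)}.
\]
By Lemma~\ref{lm:generic}, $\J^*$ is closed under intersection, and
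$\ip{\overline{P(x,I)}}{\overline{P(x,I')}}$ is within $d/s$ of
$F(I\cap I')$. Moreover,
\[
\sum_{I,I'\subseteq J}\mu(I,J)\mu(I',J)F(I\cap I')
=\sum_{K\subseteq J}w(K)
\Bigl(\sum_{K\subseteq I\subseteq J}\mu(I,J)\Bigr)^2=w(J).
\]
Therefore
\begin{equation}\label{eq:v}
\bigl|\,\|v\|^2-w(J)\bigr|\leq\kappa^2d/s .
\end{equation}
As $s>\kappa^2d/\omega$, it follows that $w(J)\geq0$.

We now change the labels. The new positions are the sets $J\in\J^*$ with
$w(J)>0$. The entry of $x$ in position $J$ is the pair $(J,x|_J)$, and
the weight of this position is $w(J)$. The points are the pairs which
occur. Two vectors $x,y$ agree in position $J$ if and only if
$J\subseteq I(x,y)$. So $\ip xy$ is the total weight of the new
positions in which they agree, and in particular the new labeling is
injective. For $I\in\J$, let $\widetilde I$ be the set of new positions
contained in $I$. Its weight $F(I)$ is less than $1$, so $\widetilde I$
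is a proper subset of the positions, and $P(x,I)$ is a sunflower with
kernel $\widetilde I$. Thus $X'$ is an $s$-homogeneous code of width at
most $t_0:=2^d$.

It remains to count the points. Identify each $x\in X'$ with
$\sum_J\sqrt{w(J)}\,e_{(J,x|_J)}$, and let $\Pi$ be the orthogonal
projection onto the span of $X'$. Then $\Pi$ has rank at most $n$. Let
$e=e_{(J,x|_J)}$, and let $v$ be as above. All members of $P(x,J)$ agree
with $x$ on $J$, and for $I\subsetneq J$ at most one member of $P(x,I)$
does. Hence $\ip ve\geq\sqrt{w(J)}\,(1-\kappa/s)$. Since $v$ lies in the
span of $X'$, we obtain from (\ref{eq:v}) that
\[
\|\Pi e\|^2\geq\frac{\ip ve^2}{\|v\|^2}
\geq\frac{(1-\kappa/s)^2}{1+\kappa^2d/(s\omega)}\geq\frac12 .
\]
The sum of $\|\Pi e\|^2$ over all points is the trace of $\Pi$. So there
are at most $2n$ points.
\end{proof}

\begin{cor}\label{cor:lattice}For every positive integer $m$, there is $c_m>0$ with the following
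property. Let $n\geq m$, and let $X$ be a set of vectors of norm $m$ in
$\R^n$ with integral inner products. Then $X$ has a subset of size at
least $c_m|X|$ which is isometric to a set of $(0,1)$-vectors in $\R^n$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to $X/\sqrt m$. Each $mw_i$ is an integer
between $1$ and $m$. Replacing each point of $V_i$ by $mw_i$ new points,
we obtain a family of $m$-subsets of a set of size $2mn$. A random
$n$-subset of this set contains a given member with probability
$\binom nm/\binom{2mn}{m}\geq(2m^2)^{-m}$.
\end{proof}

\begin{theorem}\label{thm:order}
For every admissible set $L$, there are an integer $r$ and a $k$-element
set $S$ such that
\[
N_L(n)=\Theta\bigl(M(n,r,S)\bigr).
\]
If $\alpha_1,\dots,\alpha_k$ are rational, then $r$ can be any common
denominator, and $S=\{r\alpha_1,\dots,r\alpha_k\}$.
\end{theorem}

\begin{proof}
Let $\Phi$ be the finite set of linear forms in $k+1$ variables with
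integral coefficients whose absolute values have sum at most
$t_0\kappa+1$. Put $\alpha:=(\alpha_1,\dots,\alpha_{k+1})$. Consider the
affine space on which the last coordinate is $1$ and all forms of $\Phi$
vanishing at $\alpha$ vanish. It is defined over the rationals, so its
rational points are dense. Hence there is a rational point $\alpha'$,
arbitrarily close to $\alpha$, such that $\alpha'_{k+1}=1$ and every
form in $\Phi$ has the same sign (positive, zero, or negative) at
$\alpha$ and $\alpha'$. If $\alpha$ is rational, then we take
$\alpha'=\alpha$. The set $L':=\{\alpha'_1,\dots,\alpha'_k\}$ is
admissible with the same $k$ and $\gamma$, and so with the same $t_0$
and $\kappa$. Let $r$ be a common denominator of $L'$, and put $S:=rL'$.

Take a largest $L$-code in $\R^n$, and a homogeneous subcode as in
Theorem~\ref{thm:main}. Its weights are $w_i=\ell_i(\alpha)$, where the
coefficients of the form $\ell_i$ have absolute sum at most $\kappa$.
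Put $w'_i:=\ell_i(\alpha')$. By the choice of $\alpha'$, we have
$w'_i>0$, and $\sum_{i\in I}w_i=\alpha_j$ implies
$\sum_{i\in I}w'_i=\alpha'_j$. Replacing each point of $V_i$ by $rw'_i$
new points, we obtain a $(2rn,r,S)$-system. Thus
$N_L(n)=O(M(2rn,r,S))$.

Conversely, a largest $(n,r,S)$-system gives an $L'$-code in $\R^n$ by
Example~\ref{ex:system}. Apply Theorem~\ref{thm:main} to it, and change
the weights from $\alpha'$ to $\alpha$ in the same way. The vectors
$\sum_i\sqrt{w_i}\,e_{x_i}$ then form an $L$-code in $\R^{2n}$. Thus
$M(n,r,S)=O(N_L(2n))$. The theorem follows, since a constant factor in
$n$ changes $M(n,r,S)$ by at most a constant factor.
\end{proof}

\begin{cor}\label{cor:rational}
The order of magnitude of $N_L(n)$ depends only on the non-negative
elements of the admissible set $L$. For every rational number
$\rho\geq1$, there is a finite set $L$ with $N_L(n)=\Theta(n^\rho)$.
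\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, a positive proportion of an $L$-code has no
negative inner product. The second assertion follows from
Theorems~\ref{thm:order} and~\ref{thm:known} (iv).
\end{proof}

\begin{remark}
Theorems~\ref{thm:order} and~\ref{thm:known} (i) recover the bound
$N_L(n)=O(n^k)$ of \cite{BDKS} for fixed $L$. Repeated use of
Theorem~\ref{thm:main} therefore partitions every $L$-code into
$O(\log n)$ homogeneous codes. This order is best possible. Indeed,
suppose that the roots $e_i-e_j$ of $A_n$ are colored so that no two
roots of the same color have negative inner product. Let $C_i$ be the
set of colors of the roots $e_i-e_j$ with $j\neq i$. The color of
$e_i-e_j$ lies in $C_i\setminus C_j$. So the $n+1$ sets $C_i$ are
distinct, and there are at least $\log_2(n+1)$ colors.
\end{remark}

\subsection{The codes of order greater than $n^{k-1}$}

In this subsection, we assume that $k\geq2$, and we put
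\[
\delta:=\alpha_2-\alpha_1,\qquad
l_j:=\frac{\alpha_j-\alpha_1}{\delta},\qquad
r:=l_{k+1},\qquad S:=\{l_1,\dots,l_k\}.
\]
Thus $l_1=0$, $l_2=1$, and $r>1$. For a set $I$ of positions of a
homogeneous code, we write $w(I):=\sum_{i\in I}w_i$.

\begin{lemma}\label{lm:blocks}
Let $X$ be an $s$-homogeneous $L$-code with structure $\J$, width $t<s$,
and $v$ points. Suppose that $|X|>v^{k-1}$. Then $l_1,\dots,l_{k+1}$ are
integers, and $[t]$ is a disjoint union $I_0\cup B_1\cup\dots\cup B_r$
such that the following hold:
\begin{itemize}
\item[{\rm(i)}] $w(I_0)=\alpha_1$ and $w(B_a)=\delta$ for all $a$;
\item[{\rm(ii)}] $I_0$ and all sets $I_0\cup B_a$ belong to $\J$;
\item[{\rm(iii)}] every member of $\J$ is the union of $I_0$ and some of
the $B_a$.
\end{itemize}
In particular, $|X|\leq M(v,r,S)$.
\end{lemma}

\begin{proof}
For $Q\subseteq[t]$, let $\cl(Q)$ be the smallest member of $\J^*$
containing $Q$. It exists by Lemma~\ref{lm:generic}. If $|Q|\leq k-1$,
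then two distinct vectors of $X$ agree on $Q$, so $\cl(Q)\neq[t]$. Put
$I_0:=\cl(\emptyset)$, and let $i_1\notin I_0$ be arbitrary. We can
choose $i_2,\dots,i_{k-1}$ successively so that
\[
I_0\subsetneq\cl(\{i_1\})\subsetneq\dots\subsetneq
\cl(\{i_1,\dots,i_{k-1}\})\neq[t].
\]
The weights of these $k$ members of $\J$ are strictly increasing, and
they are non-negative elements of $L$. So they are
$\alpha_1,\dots,\alpha_k$. In particular, $w(I_0)=\alpha_1$, and
$w(\cl(\{i\}))=\alpha_2$ for every $i\notin I_0$.

If $j\in\cl(\{i\})\setminus I_0$, then
$\cl(\{j\})\subseteq\cl(\{i\})$. These sets have the same weight, so
they are equal. Thus the distinct sets $\cl(\{i\})\setminus I_0$
partition $[t]\setminus I_0$ into parts $B_a$ of weight $\delta$, and
(i)--(iii) follow. Each of $\alpha_1,\dots,\alpha_{k+1}$ is the weight
of a member of $\J^*$. So each $l_j$ is an integer, and there are $r$
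parts. Keeping one position from each $B_a$ turns $X$ into a
$(v,r,S)$-system.
\end{proof}

\begin{cor}\label{cor:div}
Let $L$ be admissible with $k\geq2$. Then $N_L(n)=O(n^{k-1})$ unless
\[
\frac{\alpha_{i+2}-\alpha_{i+1}}{\alpha_{i+1}-\alpha_i}\in\Z
\qquad\text{for all }1\leq i<k .
\]
If $k=2$, then $N_L(n)=\Theta(n^2)$ if
$(1-\alpha_1)/(\alpha_2-\alpha_1)$ is an integer, and $N_L(n)=\Theta(n)$
otherwise.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main} with $s>t_0$ and Lemma~\ref{lm:blocks}, either
$cN_L(n)\leq(2n)^{k-1}$, or all $l_j$ are integers and
$cN_L(n)\leq M(2n,r,S)$. Now apply Theorem~\ref{thm:known} (ii). For
$k=2$, the quadratic lower bound follows from Example~\ref{ex:system}
and Theorem~\ref{thm:known} (iii). The linear one holds since the
positive definite matrix of order $n$ with diagonal entries $1$ and all
other entries $\alpha_1$ is the Gram matrix of an $L$-code.
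\end{proof}

The case $k=2$ determines the order of magnitude of the number of lines
in $\R^n$ with any two prescribed angles. We now show that if $L$ has no
negative element, then the homogeneous parts of a code fit together into
a single set system.

\begin{theorem}\label{thm:top}
Let $L=\{\alpha_1,\dots,\alpha_k\}\subseteq[0,1)$ with $k\geq2$, and
suppose that $l_1,\dots,l_{k+1}$ are integers. Then every $L$-code $X$
in $\R^n$ has a subset $X'$ with $|X\setminus X'|=O(n^{k-1})$ for which
there are $r$-subsets $A_x\subseteq[n]$ satisfying
\begin{equation}\label{eq:system}
\ip xy=\alpha_1+\delta\,|A_x\cap A_y|
\end{equation}
for all $x,y\in X'$. Consequently,
\[
M(n,r,S)\leq N_L(n)\leq M(n,r,S)+O(n^{k-1}).
\]
\end{theorem}

\begin{proof}
Let $s$ be large in terms of $L$, and let $c=c(L,s)$. As long as more
than $c^{-1}(2n)^{k-1}$ vectors of $X$ are left, remove from them a
homogeneous code given by Theorem~\ref{thm:main}. Let $X_1$ be the union
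of the removed codes. Then $|X\setminus X_1|=O(n^{k-1})$, and
Lemma~\ref{lm:blocks} applies to each removed code.

We first construct sets $A_x$ satisfying (\ref{eq:system}) on $X_1$,
without a bound on the number of points. We write $\approx$ for equality
up to an error which is bounded by a function of $L$ and $s$ tending to
$0$ as $s\to\infty$. For $x\in X_1$ and $a\in[r]$, using the homogeneous
code which contains $x$, put
\[
o_x:=\overline{P(x,I_0)},\qquad
p_{x,a}:=\overline{P(x,I_0\cup B_a)},\qquad
u_{x,a}:=p_{x,a}-o_x .
\]
By Lemma~\ref{lm:generic}, for $a\neq a'$ we have
\begin{gather*}
\|o_x\|^2\approx\ip{o_x}{p_{x,a}}\approx\ip{p_{x,a}}{p_{x,a'}}
\approx\ip x{o_x}\approx\alpha_1,\\
\|p_{x,a}\|^2\approx\ip x{p_{x,a}}\approx\alpha_2 .
\end{gather*}
So $o_x,u_{x,1},\dots,u_{x,r}$ are nearly orthogonal, and
$\|u_{x,a}\|^2\approx\ip x{u_{x,a}}\approx\delta$. Since
$\alpha_1+r\delta=1$, it follows that
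\begin{equation}\label{eq:sum}
x\approx o_x+u_{x,1}+\dots+u_{x,r}.
\end{equation}

Let $x,y\in X_1$, possibly in different homogeneous codes. By
Remark~\ref{rem:two}, each of $\ip{o_x}{o_y}$ and
$\ip{p_{x,a}}{p_{y,a'}}$ is $\approx$ an element of $L\cup\{1\}$. By the
Cauchy--Schwarz inequality, this element is at most $\alpha_1$ in the
first case, and at most $\alpha_2$ in the second. As $L$ has no negative
element, we get $\ip{o_x}{o_y}\approx\alpha_1$, and hence
$o_x\approx o_y$. It follows that
\[
\ip{u_{x,a}}{u_{y,a'}}\approx\ip{p_{x,a}}{p_{y,a'}}-\alpha_1
\approx0\ \text{ or }\ \delta .
\]
Thus $\|u_{x,a}-u_{y,a'}\|\approx\sqrt{2\delta}$ or $0$. For large $s$,
the second case defines an equivalence relation on the pairs $(x,a)$.
Let $V$ be the set of classes, and let $A_x$ be the set of the $r$
distinct classes of $(x,1),\dots,(x,r)$. By (\ref{eq:sum}), the two
sides of (\ref{eq:system}) are $\approx$ equal. Both lie in
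$\alpha_1+\delta\Z$, so they are equal.

Next we reduce the number of points. Let $U\subseteq\R^V$ be the span of
the vectors $\one_{A_x}$ with $x\in X_1$. By (\ref{eq:system}), the Gram
matrix of $X_1$ is $\delta$ times the Gram matrix of these vectors plus
a positive semidefinite matrix. Hence $\dim U\leq n$. For $p\in V$, let
$\nu_p$ be the squared distance from $e_p$ to $U$. Then
\begin{equation}\label{eq:nu}
0\leq\nu_p\leq1,\qquad\sum_{p\in V}\nu_p=|V|-\dim U\geq|V|-n .
\end{equation}
Let $\A_p$ be a largest family of sets $A_x$ which contain $p$ and are
otherwise pairwise disjoint, and put $T_p:=|\A_p|$. The mean of their
incidence vectors shows that $\nu_p\leq(r-1)/T_p$.

We claim that $T_p\geq s$. Let $p$ be the class of $(x,a)$. Every
$y\in P(x,I_0\cup B_a)$ satisfies $p_{y,a}=p_{x,a}$, so $p\in A_y$. Any
two of these $s$ vectors have inner product $\alpha_2$, so their sets
meet only in $p$. This proves the claim. As $s\geq2r$, we get
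$\nu_p\leq1/2$, and (\ref{eq:nu}) gives $|V|\leq2n$.

If $|V|\leq n$, then we take $X'=X_1$. Otherwise, let $V_0$ consist of
the $|V|-n$ points with the smallest values $T_p$. By (\ref{eq:nu}),
\[
\sum_{p\in V_0}T_p\leq\sum_{p\in V}\nu_pT_p\leq2n(r-1).
\]
By maximality, every set $A_x$ containing $p$ also contains one of the
$(r-1)T_p$ other points covered by $\A_p$. The sets containing two given
points have at most $k-2$ intersection sizes, so there are at most
$(2n)^{k-2}$ of them by Theorem~\ref{thm:known} (i). Hence at most
$(r-1)^2(2n)^{k-1}$ of the sets $A_x$ meet $V_0$. Deleting the
corresponding vectors from $X_1$, we obtain $X'$. The lower bound on
$N_L(n)$ is Example~\ref{ex:system}.
\end{proof}

\begin{cor}\label{cor:asymp}
Let $L=\{\alpha_1,\dots,\alpha_k\}\subseteq[0,1)$ with $k\geq2$. Then
\[
N_L(n)\leq\prod_{i=1}^k\frac{\alpha_2-\alpha_1}{1-\alpha_i}\cdot n^k
+O(n^{k-1}).
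\]
This is asymptotically sharp if $\alpha_1,\dots,\alpha_k$ is an
arithmetic progression and $r$ is an integer. In particular, if $k=2$
and $r=(1-\alpha_1)/(\alpha_2-\alpha_1)$ is an integer, then
$N_L(n)=n^2/(r(r-1))+O(n)$.
\end{cor}

\begin{proof}
If some $l_j$ is not an integer, then $N_L(n)=O(n^{k-1})$ by
Corollary~\ref{cor:div}. Otherwise, combine Theorem~\ref{thm:top} with
Theorem~\ref{thm:known} (ii) and (iii), noting that
$r-l_i=(1-\alpha_i)/\delta$.
\end{proof}

\begin{remark}
In general, $N_L(n)$ is not equal to $M(n,r,S)$. For
$L=\{0,\frac14,\frac12\}$, the vectors $\frac12\one_A$ of an
$(n,4,\{0,1,2\})$-system together with $e_1,\dots,e_n$ form an $L$-code.
\end{remark}

\subsection{The graphs with smallest eigenvalue at least $-m$}

For graphs, the error term can be removed. The bound below should be
compared with the bound $\binom{n+1}2$ of F.~K.~Bell and P.~Rowlinson
\cite{BR}, which holds for any eigenvalue other than $0$ and $-1$ whose
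eigenspace has codimension $n>2$.

\begin{theorem}\label{thm:graph}
For every integer $m\geq2$, there are constants $C$ and $n_0$ with the
following property. Let $G$ be a graph with adjacency matrix $A$ and
smallest eigenvalue at least $-m$, and let $n$ be the rank of $A+mI$.
Then the following hold:
\begin{itemize}
\item[{\rm(i)}] After the deletion of at most $Cn$ vertices, $G$ is a
$\{\mathfrak K_{1,m}\}$-line graph with at most $n$ fat vertices.
\item[{\rm(ii)}] If $n\geq n_0$, then $G$ has at most
$n(n-1)/(m(m-1))$ vertices. Equality holds if and only if $G$ is the
block graph of a Steiner system $S(2,m,n)$.
\end{itemize}
\end{theorem}

\begin{proof}
The statement (i) is Theorem~\ref{thm:top} for $L=\{0,1/m\}$. We show
(ii). Let $X\subseteq\R^n$ have Gram matrix $A+mI$, and suppose that $n$
is large and $|X|\geq n(n-1)/(m(m-1))$. It suffices to show that $X$
consists of $(0,1)$-vectors in some orthonormal basis of $\R^n$. Indeed,
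their supports then form an $(n,m,\{0,1\})$-system. Counting pairs of
points gives the bound, with equality exactly for Steiner systems.

By (i), all but $O(n)$ vectors of $X$ are isometric to the incidence
vectors of an $(n,m,\{0,1\})$-system. As long as some point lies in
fewer than $n/(2m^2)$ remaining members, discard this point and these
members. Let $\A$ be the remaining system, on a set $V$ of $n-j$ points.
Then
\[
\frac{n(n-1)}{m(m-1)}-O(n)-\frac{jn}{2m^2}\leq|\A|\leq
\frac{(n-j)(n-j-1)}{m(m-1)} .
\]
Since $n(n-1)-(n-j)(n-j-1)\geq j(n-1)$, we obtain $j=O(1)$. Hence the
graph $\Gamma$ of the pairs in $V$ not covered by $\A$ has $O(n)$ edges,
and its spectral radius is $O(\sqrt n)$. Let $d_p\geq n/(2m^2)$ be the
number of members of $\A$ containing $p$. For non-zero $\xi\in\R^V$, we
have
\[
\sum_{B\in\A}\ip\xi{\one_B}^2=\Bigl(\sum_p\xi_p\Bigr)^2
+\sum_p(d_p-1)\xi_p^2-2\sum_{\{p,q\}\in E(\Gamma)}\xi_p\xi_q>0 .
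\]
So the vectors $\one_B$ with $B\in\A$ span $\R^V$. We may therefore
write $\R^n=\R^V\oplus\R^j$ in such a way that these vectors belong to
$X$.

Let $x\in X$, and write $x=\xi+z_x$ with $\xi\in\R^V$ and $z_x\in\R^j$.
Fix $p\in V$. The $d_p$ vectors $\one_B-e_p$ with $p\in B\in\A$ are
pairwise orthogonal and have norm $m-1$. By Bessel's inequality, one of
them with $\one_B\neq x$ has inner product $O(n^{-1/2})$ with $x$. So
$\xi_p$ is within $O(n^{-1/2})$ of $0$ or $1$. Thus
$\xi=\one_{S_x}+\theta$, where $S_x\subseteq V$ and all entries of
$\theta$ are $O(n^{-1/2})$. For $B\in\A$, the number
$\ip\theta{\one_B}$ is an integer of absolute value less than $1$, so it
is $0$. Hence $\theta=0$, and
\[
x=\one_{S_x}+z_x,\qquad|S_x|\leq m .
\]

The vectors $z_x$ have integral inner products and norm at most $m$, and
they lie in a space of dimension $O(1)$. So they take only $O(1)$
distinct values. Let $Z$ be the set of non-zero values which are taken
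at least $m+2$ times, and let $z\in Z$. Two distinct vectors $y,y'\in X$
with $z_y=z_{y'}=z$ satisfy $|S_y\cap S_{y'}|+\|z\|^2\leq1$. So $z$ is a
unit vector, and these sets $S_y$ are pairwise disjoint. For any
$x\in X$, we can therefore choose such a vector $y\neq x$ with
$S_y\cap S_x=\emptyset$, and then
\begin{equation}\label{eq:z}
\ip{z_x}{z}=\ip xy\in\{0,1\}.
\end{equation}
In particular, $Z$ is an orthonormal set.

All but $O(1)$ vectors of $X$ are $(0,1)$-vectors with respect to
$\{e_p\mid p\in V\}\cup Z$. If $|Z|<j$, then this gives
\[
|X|\leq\frac{(n-1)(n-2)}{m(m-1)}+O(1),
\]
which contradicts our assumption. Hence $Z$ is a basis of $\R^j$. By
(\ref{eq:z}), every vector of $X$ is then a $(0,1)$-vector with respect
to the orthonormal basis $\{e_p\mid p\in V\}\cup Z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDKS}
I.~Balla, F.~Dr\"axler, P.~Keevash, and B.~Sudakov,
Equiangular lines and spherical codes in Euclidean space,
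\emph{Invent. Math.} \textbf{211} (2018), 179--212.

\bibitem{BR}
F.~K.~Bell and P.~Rowlinson,
On the multiplicities of graph eigenvalues,
\emph{Bull. London Math. Soc.} \textbf{35} (2003), 401--408.

\bibitem{Bukh}
B.~Bukh,
Bounds on equiangular lines and on related spherical codes,
\emph{SIAM J. Discrete Math.} \textbf{30} (2016), 549--554.

\bibitem{CGSS}
P.~J.~Cameron, J.~M.~Goethals, J.~J.~Seidel, and E.~E.~Shult,
Line graphs, root systems, and elliptic geometry,
\emph{J. Algebra} \textbf{43} (1976), 305--327.

\bibitem{CKLY}
M.-Y.~Cao, J.~H.~Koolen, J.-Y.~Liu, and Q.~Yang,
A structure theory for signed graphs with fixed smallest eigenvalue,
arXiv:2602.20783.

\bibitem{CH}
A.~Chevalier and E.~Hrushovski,
Piecewise interpretable Hilbert spaces,
arXiv:2110.05142.

\bibitem{DGS}
P.~Delsarte, J.~M.~Goethals, and J.~J.~Seidel,
Spherical codes and designs,
\emph{Geom. Dedicata} \textbf{6} (1977), 363--388.

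\bibitem{DEF}
M.~Deza, P.~Erd\H{o}s, and P.~Frankl,
Intersection properties of systems of finite sets,
\emph{Proc. London Math. Soc.} (3) \textbf{36} (1978), 369--384.

\bibitem{Fra}
P.~Frankl,
All rationals occur as exponents,
\emph{J. Combin. Theory Ser. A} \textbf{42} (1986), 200--206.

\bibitem{Fur}
Z.~F\"uredi,
On finite set-systems whose every intersection is a kernel of a star,
\emph{Discrete Math.} \textbf{47} (1983), 129--132.

\bibitem{HHH}
L.~Hambardzumyan, H.~Hatami, and P.~Hatami,
Dimension-free bounds and structural results in communication
complexity,
\emph{Israel J. Math.} \textbf{253} (2023), 555--616.

\bibitem{Hof}
A.~J.~Hoffman,
On graphs whose least eigenvalue exceeds $-1-\sqrt2$,
\emph{Linear Algebra Appl.} \textbf{16} (1977), 153--165.

\bibitem{JKMT}
H.~J.~Jang, J.~Koolen, A.~Munemasa, and T.~Taniguchi,
On fat Hoffman graphs with smallest eigenvalue at least $-3$,
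arXiv:1110.6821.

\bibitem{JTYZZ}
Z.~Jiang, J.~Tidor, Y.~Yao, S.~Zhang, and Y.~Zhao,
Equiangular lines with a fixed angle,
\emph{Ann. of Math.} (2) \textbf{194} (2021), 729--743.

\bibitem{JTYZZ2}
Z.~Jiang, J.~Tidor, Y.~Yao, S.~Zhang, and Y.~Zhao,
Spherical two-distance sets and eigenvalues of signed graphs,
\emph{Combinatorica} \textbf{43} (2023), 203--232.

\bibitem{KKY}
H.~K.~Kim, J.~H.~Koolen, and J.~Y.~Yang,
A structure theory for graphs with fixed smallest eigenvalue,
\emph{Linear Algebra Appl.} \textbf{504} (2016), 1--13.

\bibitem{KYY3}
J.~H.~Koolen, J.~Y.~Yang, and Q.~Yang,
On graphs with smallest eigenvalue at least $-3$ and their lattices,
\emph{Adv. Math.} \textbf{338} (2018), 847--864.

\bibitem{KYY}
J.~H.~Koolen, Q.~Yang, and J.~Y.~Yang,
A generalization of a theorem of Hoffman,
arXiv:1612.07085.

\bibitem{LRS}
D.~G.~Larman, C.~A.~Rogers, and J.~J.~Seidel,
On two-distance sets in Euclidean space,
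\emph{Bull. London Math. Soc.} \textbf{9} (1977), 261--267.

\bibitem{LSZ}
S.~Lepsveridze, A.~Saatashvili, and Y.~Zhao,
Uniacute spherical codes,
\emph{Combinatorica} \textbf{45} (2025).

\bibitem{MST}
A.~Munemasa, Y.~Sano, and T.~Taniguchi,
Fat Hoffman graphs with smallest eigenvalue at least $-1-\tau$,
arXiv:1111.7284.

\bibitem{Noz}
H.~Nozaki,
A generalization of Larman--Rogers--Seidel's theorem,
\emph{Discrete Math.} \textbf{311} (2011), 792--799.

\bibitem{RW}
D.~K.~Ray-Chaudhuri and R.~M.~Wilson,
On $t$-designs,
\emph{Osaka J. Math.} \textbf{12} (1975), 737--744.

\bibitem{Rodl}
V.~R\"odl,
On a packing and covering problem,
\emph{European J. Combin.} \textbf{6} (1985), 69--78.

\bibitem{Wil}
R.~M.~Wilson,
An existence theory for pairwise balanced designs, III,
\emph{J. Combin. Theory Ser. A} \textbf{18} (1975), 71--79.

\bibitem{WN}
R.~Woo and A.~Neumaier,
On graphs whose smallest eigenvalue is at least $-1-\sqrt2$,
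\emph{Linear Algebra Appl.} \textbf{226--228} (1995), 577--591.

\end{thebibliography}

\end{document}
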